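\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spl}{Spl}

\title{On rational self-maps of hyperk\"ahler fourfolds of Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the locally complete family of hyperk\"ahler fourfolds of generalized Kummer type with a polarization of square $2$ and divisibility $2$.
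We prove two results.
(1) An extension of complexes attached to three double points on a Jacobian surface persists under deformations of the surface, after suitable Fourier--Mukai transforms.
(2) Every member of the family has a dominant rational self-map of degree $16$.
Thus the varieties of lines on cubic fourfolds are not the only hyperk\"ahler fourfolds of Picard number one with a self-map of degree greater than one.
\end{abstract}

\noindent
{\small Keywords: hyperk\"ahler manifolds; rational self-maps; Fourier--Mukai transforms.\\
Mathematics Subject Classification 2020: Primary 14J42; Secondary 14E05, 14F08.}

\section*{Introduction}

The variety of lines on a cubic fourfold is a hyperk\"ahler fourfold with a rational self-map of degree $16$, discovered by Voisin \cite{Vo}.
The other standard self-maps of degree greater than one on hyperk\"ahler manifolds come from multiplication on an abelian surface or on the fibres of a Lagrangian fibration (see \cite{Ba}, \cite{Ve}).
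They require Picard number at least two.
Voisin's map exists on a locally complete family, and this is the basis of its applications to dense orbits \cite{AC} and to rational points \cite{AV}.

It is a basic problem to decide which other locally complete families carry such a map.
For $K3$ surfaces none is expected (see \cite{De}, \cite{Ch}, and \cite{EHK} Problem 8).
To our knowledge, the literature contains no other hyperk\"ahler fourfold of Picard number one with a self-map of degree greater than one, and no such example of Kummer type in any dimension.

In this paper, we give such a family.
Let $\mathfrak{M}$ be the moduli space of complex polarized fourfolds $(X,H)$ of generalized Kummer type, where $H$ has square $2$ and divisibility $2$ for the Beauville--Bogomolov form $q$.
It is irreducible of dimension $4$ (\cite{On}, \cite{Va} Section 2), and its very general member has Picard number one.
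Our main result (Theorem \ref{ThmMain}) is that every member has a rational map
$$
\varphi:X\dashrightarrow X \qquad\text{with}\qquad \varphi^*\sigma=-2\sigma,\qquad \deg\varphi=16,
$$
where $\sigma$ is the holomorphic symplectic form.
Table 1 compares the two families.

\begin{table}[h]
\centering
\begin{tabular}{ccc}
\toprule
 & Varieties of lines & Members of $\mathfrak{M}$\\
\midrule
Deformation type & $K3^{[2]}$ & ${\rm Kum}_2$\\
Square, divisibility & $6,\ 2$ & $2,\ 2$\\
Number of moduli & $20$ & $4$\\
Degree of the map & $16$ & $16$\\
\bottomrule
\end{tabular}
\caption{Two locally complete families with self-maps}
\end{table}

We start from the generalized Kummer fourfold $K$ of a Jacobian surface $(A,\Theta)$.
It parametrizes sheaves $E=I_Z(\Theta)$ with $Z$ of length $3$.
There is an autoequivalence $\Psi$ of $D^b(A)$ with $\Psi^3=[-2]$, and $\Ext^1(E,\Psi E)$ is one-dimensional for general $Z$.
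The corresponding extension determines a new point of $K$.
There are two difficulties in deforming this construction.
\begin{itemize}
\item The expected dimension of $\Ext^1(E,\Psi E)$ is zero, so the extension could disappear.
We show that it does not (Theorem \ref{ThmPersist}).
Otherwise its locus of existence would specialize to an invariant divisor on $K$, and the Lefschetz formula excludes this divisor.
\item Deformations of $(A,\Theta)$ give only three of the four moduli.
We take $A$ of higher Picard number and apply Fourier--Mukai transforms before deforming.
This gives maps of bounded degree over infinitely many hypersurfaces of $\mathfrak{M}$, which suffices.
\end{itemize}

Several ingredients have precedents.
Transforms of ideal sheaves on $A$ were studied by Maciocia \cite{Ma}.
The relation of $K$ to $|3\Theta|$ and the Coble cubic is developed in \cite{BMT} and \cite{ABGR}.
H. Chen \cite{HC} described another map of Voisin, from pairs of lines to twisted cubics, by extensions of complexes.
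Density arguments for moduli spaces of sheaves appear in \cite{MM}.
The noncommutative abelian surfaces of Bayer, Perry, Pertusi and Zhao (see \cite{Pt} Example 3.20) are another way to reach the fourth modulus; we do not use them.

\section{Kummer fourfolds and moduli of complexes}

\subsection{The Kummer fourfold of a Jacobian}

Let $A=\CC^2/(\ZZ^2+\Omega\ZZ^2)$ be the Jacobian of a smooth curve of genus $2$.
Let $\vartheta$ be the Riemann theta function, and put
$$
\Theta_a=\{w \mid \vartheta(w-a)=0\},\qquad \Theta=\Theta_0,\qquad P_a=\cO(\Theta_a-\Theta).
$$
The function $\vartheta$ is even and does not vanish on $\frac12\ZZ^2$.

Let $K\subset A^{[3]}$ be the fourfold of subschemes with sum $0$.
Let $\mu$ be the divisor class on $K$ induced by $\Theta$, and let $2\delta$ be the class of the non-reduced locus.
These classes are orthogonal, with $q(\mu)=2$ and $q(\delta)=-6$.
The class
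$$
H=2\mu-\delta
$$
has square $2$ and divisibility $2$.
It is the determinant of the bundle with fibres $H^0(\cO_Z(2\Theta))$.

\begin{prop}[\cite{ABGR} Section 6]\label{PropABGR}
The class $H$ is nef and big.
The subschemes contained in a translate of $\Theta$ form a prime divisor $\Delta\subset K$ of class $3\mu-2\delta$.
\end{prop}

Let $\iota=-1_A$.
The group $\Gamma=A[3]\rtimes\langle\iota\rangle$ of order $162$ acts on $K$.
The point
$$
Z_0=\{(\tfrac12,0),\ (0,\tfrac12),\ (-\tfrac12,-\tfrac12)\}
$$
is an isolated fixed point of $\iota$.

For $(x,a)\in A^2$, put $a'=-x-a$.
If $a\neq a'$ and $x\notin\Theta_a\cup\Theta_{a'}$, we set
$$
Z(x,a)=(\Theta_a\cap\Theta_{a'})\sqcup\{x\}.
$$
The intersection has length $2$ and sum $a+a'$, so $Z(x,a)\in K$.
Let $U\subset K$ be the set of these points.

\begin{lem}\label{LemU}
(1) The map $(x,a)\mapsto Z(x,a)$ is \'etale.
The set $U$ is open, $\Gamma$-invariant and disjoint from $\Delta$, and $K\setminus(U\cup\Delta)$ has codimension at least $2$.

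(2) For each $x\in Z_0$, there is $a$ with $Z_0=Z(x,a)$ and $x\neq a,a'$.
\end{lem}

\begin{proof}
(1) A subscheme $Y$ of length $2$ lies on one or two translates of $\Theta$, since the difference map $\Theta\times\Theta\to A$ and the Gauss map have degree $2$.
If $Y\subset\Theta_a$ has sum $s$, the involution $w\mapsto s-w$ shows that $Y\subset\Theta_{s-a}$.
The two translates coincide only if $Y-a$ is a canonical divisor of $\Theta$.
Thus a point of $K\setminus(U\cup\Delta)$ is punctual, or contains a tangent vector in one of six directions, or has all its differences on a fixed curve.
These loci have codimension at least $2$.
The map is therefore dominant.
It pulls back the volume form of $K$ to a non-zero holomorphic $4$-form on $A^2$, so it is \'etale wherever it is defined.

(2) We have $\Theta\cap A[2]=\{\kappa=1\}$ for a quadratic form $\kappa$ on $A[2]$ vanishing on the Lagrangian plane $W=Z_0\cup\{0\}$.
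On the coset $x^\perp\setminus W$, the form $\kappa$ has exactly two zeros, $a$ and $a'=a+x$.
Since $\kappa(a+w)=\langle a,w\rangle$ for $w\in W$, both translates contain $Z_0\setminus\{x\}$ and avoid $x$.
\end{proof}

\subsection{Moduli of complexes on abelian surfaces}

We use the Mukai vector $v(E)={\rm ch}(E)$ and the pairing
$$
\langle(r,c,s),(r',c',s')\rangle=cc'-rs'-r's,
$$
so that $\chi(E,F)=-\langle v(E),v(F)\rangle$.
A family $\cF$ of complexes of class $v$ over a base $B$ gives the Mukai homomorphism
$$
\theta_\cF:v^\perp\to H^2(B),\qquad u\mapsto[p_{B*}({\rm ch}(\cF)\,u^\vee)]_2 .
$$
It is unchanged if $\cF$ is twisted by a line bundle on $B$, and it is a morphism of Hodge structures if $B$ is compact K\"ahler.
For the universal family on $K$, it is a Hodge isometry onto $H^2(K,\ZZ)$ (\cite{Yo} Theorem 0.2).

Let $\cA\to T$ be a projective abelian scheme of relative dimension $2$ over a smooth pointed curve $(T,0)$.
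The group scheme $\cG=\cA\times_T\hat{\cA}$ acts on complexes by translations and tensor products.
Let $v$ be a Mukai vector which is algebraic on all fibres.

\begin{prop}\label{PropSpl}
(1) (\cite{Li}, \cite{Pe} Theorem 1.4)
The complexes of class $v$ with $\Ext^{<0}(E,E)=0$ and $\Hom(E,E)=\CC$ form an algebraic space $\Spl(v)$, smooth of relative dimension $v^2+2$ over $T$.

(2) (\cite{Yo} Section 4)
Put $\mathfrak{a}(E)=(\det E,\det\hat E)$, where $\hat E$ is the Fourier transform.
If $v^2\neq0$, the map $g\mapsto\mathfrak{a}(gE)$ on $\cG_t$ is a translate of an isogeny depending only on $v$.
\end{prop}

In particular, $\mathfrak{a}$ is smooth on $\Spl(v)$ when $v^2\ne 0$.
A universal complex exists if $v$ has coprime pairings with the classes of two perfect complexes on $\cA$.
We freely replace $T$ by an \'etale neighbourhood of $0$, and afterwards by a small disc.
The next lemma deals with the non-separatedness of $\Spl(v)$.

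\begin{lem}\label{LemCompact}
Let $\mathcal{S}\subset\Spl(v)$ be a subspace smooth over $T$.
Let $X$ be a compact manifold, open in $\mathcal{S}_0$, such that $\Hom(E_x,E_y)=0$ for $x\neq y$.
Over a small disc, $X$ has a Hausdorff open neighbourhood in $\mathcal{S}$ which is smooth and proper with central fibre $X$.
The same vanishing holds on each of its fibres.
\end{lem}

\begin{proof}
The locus $\{\Hom\neq0\}\subset\mathcal{S}\times_T\mathcal{S}$ is closed.
The diagonal is open in it, because a morphism close to the identity of a simple complex is an isomorphism.
The rest of the locus is closed and misses the compact set $X\times X$.
So it misses $N\times N$ for some neighbourhood $N$ of $X$.
Then $N$ is Hausdorff, and we may assume $N_0=X$.
A submersion is proper near a compact fibre.
\end{proof}

We will also use the following observation.

\begin{lem}\label{LemParity}
Let $\iota$ be an involution of a smooth germ $(B,0)$.
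Let $C=[\cO^m\xrightarrow{\,M\,}\cO^n]$ with $M(0)=0$.
Suppose that an isomorphism $\iota^*C\simeq C$ acts at $0$ by $+1$ on the first term and by $-1$ on the second.
Then $M$ vanishes on the fixed locus of $\iota$.
\end{lem}

\begin{proof}
We have $V_1\cdot\iota^*M=M\cdot V_0$ for matrices with $V_0(0)=1$ and $V_1(0)=-1$.
The operator $M\mapsto V_1M-MV_0$ is invertible near $0$.
\end{proof}

\section{An autoequivalence of order three}

\subsection{Transforms of ideal sheaves}

Let $m:A\times A\to A$ be the addition.
We consider the autoequivalence
$$
\Psi(F)=\cO(-\Theta)\otimes Rp_{2*}\big(p_1^*F\otimes m^*\cO(\Theta)\big).
$$
It is the tensor product with $\cO(\Theta)$ followed by Mukai's Fourier transform \cite{Mu}, and it commutes with $\iota$.
Let $g_{a,c}$ be translation by $a$ followed by the tensor product with $P_c$.
From the definition we get
\begin{gather}
\Psi(\cO_x)=P_{-x},\qquad \Psi(P_c)=\cO(-\Theta_c),\qquad \Psi(\cO(-\Theta_a))=\cO_{-a}[-2],\notag\\
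\Psi\, g_{a,c}=g_{c-a,-a}\,\Psi. \label{EqConj}
\end{gather}
Hence $\Psi^3=[-2]$.
Taking cones, and writing ${}^\vee$ for the derived dual, we obtain
\begin{equation}\label{EqCones}
\Psi(I_0)=\cO_\Theta[-1],\qquad \Psi(\cO_\Theta)=I_0^\vee(-\Theta),
\end{equation}
where $I_0$ is the ideal of the origin.

The vectors $\lambda_1=v(I_0)=(1,0,-1)$ and $\lambda_2=v(\cO_\Theta)=(0,\Theta,-1)$ span a positive definite lattice $\Lambda$ of type $A_2$, which $\Psi$ rotates.
The rational span of $\Lambda^\perp$ is generated by $f=(2,-\Theta,2)$ and $\Theta^\perp\subset H^2(A)$.
The vector $f=v(\cO_0)+v(\cO_A)+v(\cO(-\Theta))$ is fixed by $\Psi$.
On $\Theta^\perp$ the Fourier transform acts by a sign, which is $+1$ because $\Psi$ has order $3$ on cohomology.
So $\Psi$ is the identity on $\Lambda^\perp$.

For $Z\in K$, put $E_Z=I_Z(\Theta)$.
Its class is $v=\lambda_1+\lambda_2=(1,\Theta,-2)$.
For $a\in A[3]$, the functor $g_{a,-a}$ sends $E_Z$ to $E_{Z+a}$.
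By (\ref{EqConj}), the group $\Gamma$ thus acts through autoequivalences commuting with $\Psi$.

\begin{lem}\label{LemTransform}
Let $Z=Z(x,a)$, $g=g_{x,-a}$ and $g'=\Psi^{-1}g\Psi=g_{a,x+a}$.

(1) We have $\RHom(g'\cO_\Theta,gI_0)=\CC[-1]$, and the non-split extension is
\begin{equation}\label{EqFiltration}
0\to gI_0\to E_Z\to g'\cO_\Theta\to0 .
\end{equation}

(2) The maps $gI_0\to E_Z$ and $\Psi E_Z\to g\Psi\cO_\Theta$ are isomorphisms near $x$.

(3) We have $\Psi E_Z\simeq I_Z^\vee(-2\Theta)$.
\end{lem}

\begin{proof}
(1) Restricting $E_Z$ to $\Theta_a$ gives the quotient $\cO_{\Theta_a}(\Theta-\Theta_{a'})$ and the kernel $I_x(\Theta-\Theta_a)$.
This is (\ref{EqFiltration}), and it does not split since $E_Z$ is torsion free.
The group $\Ext^i$ equals $H^{i-1}(\Theta_a,\cO(\Theta_{a'}))$.
This line bundle has degree $2$ and is not canonical, as $a\neq a'$.

(2) The sheaf $g'\cO_\Theta$ is supported on $\Theta_a$.
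By (\ref{EqConj}) and (\ref{EqCones}), the complex $\Psi gI_0=\cO_{\Theta_{a'}}\otimes P_{-x}[-1]$ is supported on $\Theta_{a'}$.

(3) Applying $\Psi$ to (\ref{EqFiltration}) and dualizing gives a non-split extension
$$
0\to I_x(2\Theta-\Theta_{a'})\to(\Psi E_Z)^\vee\to\cO_{\Theta_{a'}}(2\Theta-\Theta_a)\to0 .
$$
By (1) with $a$ and $a'$ exchanged, its middle term is $I_Z(2\Theta)$.
\end{proof}

For every $Z\in K$, we have
\begin{equation}\label{EqVanish}
\Ext^i(E_Z,\Psi E_Z)=0\qquad(i\leq0).
\end{equation}
Indeed, $\Psi E_Z$ lies in non-negative degrees, and its sheaf $\cH^0$ is contained in $\Psi\cO(\Theta)$.
The latter is a semi-homogeneous, hence semistable, bundle of negative slope.

\subsection{Three double points}

For $Z\in U$, Lemma \ref{LemTransform} gives
\begin{equation}\label{EqRHom}
\RHom(\Psi E_Z,E_Z)=R\Gamma(A,I_Z\otimes I_Z(3\Theta)).
\end{equation}
There are no higher Tor sheaves.
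Since $Z$ is a local complete intersection, there is an exact sequence
\begin{equation}\label{EqTorsion}
0\to{\textstyle\bigwedge^2}(I_Z/I_Z^2)\to I_Z\otimes I_Z\to I_Z^2\to0 .
\end{equation}
The first term has length $3$, and $\chi(I_Z^2(3\Theta))=9-9=0$.
We call the three-dimensional space of morphisms $\Psi E_Z\to E_Z$ coming from the first term the \emph{torsion part}.

\begin{prop}\label{PropDouble}
(1) For general $Z\in K$, the space $\Ext^1(\Psi E_Z,E_Z)=H^1(I_Z^2(3\Theta))$ has dimension $1$.
The corresponding relation among $1$-jets of sections of $3\Theta$ involves a non-zero derivative at each point of $Z$.

(2) At $Z_0$, the spaces $\Hom$ and $\Ext^1$ in (\ref{EqRHom}) have dimensions $5$ and $2$.
Up to a common scalar, $\iota$ acts on them by $+1$ and $-1$, respectively.
\end{prop}

\begin{proof}
Write $Z=Z(x,a)=Y\sqcup\{x\}$ with $x\neq a,a'$, and choose lifts to $\CC^2$ with $x+a+a'=0$.
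We have a resolution
$$
0\to P_{x-a}\oplus P_{x-a'}\to\cO(\Theta_{-2a})\oplus\cO(\Theta_x)\oplus\cO(\Theta_{-2a'})\to I_Y^2(3\Theta)\to0 .
$$
So $H^1(I_Y^2(3\Theta))=0$, and $H^0(I_Y^2(3\Theta))$ has the basis
\begin{gather*}
s_0=\vartheta(w-a)\vartheta(w-a')\vartheta(w-x),\\
s_1=\vartheta(w-a)^2\vartheta(w+2a),\qquad s_2=\vartheta(w-a')^2\vartheta(w+2a').
\end{gather*}
The cohomology of $I_Z^2(3\Theta)$ is the kernel and cokernel of the $3\times3$ matrix of their $1$-jets at $x$.
Note that $s_0(x)\neq0$.

(1) With $d=a-a'$, we have
$$
\frac{s_1}{s_0}\cdot\frac{s_2}{s_0}=\frac{\vartheta(w-x+d)\,\vartheta(w-x-d)}{\vartheta(w-x)^2}.
$$
This is an even function of $w-x$.
For general $(x,a)$, the differentials of $s_1/s_0$ and $s_2/s_0$ at $x$ are therefore dependent.
The logarithmic differential of $s_1/s_0$ at $x$ is not identically zero in $(x,a)$, because it has a pole along $x-a\in\Theta$.
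So the general rank is $2$.

The relation involves $x$, since $H^1(I_Y^2(3\Theta))=0$.
It cannot involve only the value at $x$, since $s_0(x)\neq0$.
The same argument applies to the other two points.

(2) By Lemma \ref{LemU} and $s_0(x)\ne0$, we have $h^0=h^1\leq2$ for $I_{Z_0}^2(3\Theta)$.
Linearize $\cO(\Theta)$ so that $\vartheta$ is invariant.
The even and odd parts of $H^0(3\Theta)$ have dimensions $5$ and $4$.
Those of the space of $1$-jets along $Z_0$ have dimensions $3$ and $6$.
Hence $H^0$ is even of dimension $2$, and $H^1$ is odd of dimension $2$.
The torsion part is even.
\end{proof}

By Serre duality, a general $Z$ has a unique non-split triangle
\begin{equation}\label{EqG}
\Psi E_Z\to G_Z\to E_Z .
\end{equation}

\begin{prop}\label{PropG}
For $\Omega$ in a non-empty open subset of the Siegel space, there is $Z\in K$ such that $\dim\Ext^1(E_Z,\Psi E_Z)=1$ and $\Psi G_Z[1]$ is a torsion free sheaf of class $v$.
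\end{prop}

\begin{proof}
By semicontinuity, the dimension is at least $1$ for all $(\Omega,Z)$.
So the assertion is an open condition on $(\Omega,Z)$, and we may assume ${\rm NS}(A)=\ZZ\Theta$.

Take $Z$ general.
The relation in Proposition \ref{PropDouble} (1) is supported on a union $W\supset Z$ of three tangent vectors, and on no smaller subscheme.
The Serre construction gives a vector bundle
$$
0\to\cO(-2\Theta)\to G\to I_W(\Theta)\to0 .
$$
The complex $[G\to E_Z]$ in degrees $0,1$ has cohomology sheaves $\cO(-2\Theta)$ and $\cO_Z$.
Its Tor-amplitude is $[0,1]$, so its class in $\Ext^2(\cO_Z,\cO(-2\Theta))$ is non-zero at each point of $Z$.
These properties characterize $I_Z^\vee(-2\Theta)$.
Thus $G=G_Z$.

The bundle $G$ has $c_1=-\Theta$, and it is slope stable because $Z$ lies on no translate of $\Theta$.
Hence $H^2(G(\Theta)\otimes P)=0$ for all $P\in\hat A$.
A non-zero section of $G(\Theta)\otimes P$ vanishes in codimension $2$, and gives
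$$
0\to\cO\to G(\Theta)\otimes P\to I_Y(\Theta)\otimes P^2\to0
$$
with $Y$ of length $2$.
At most two translates of $\Theta$ contain $Y$, so at most three $P$ admit a section.
Therefore $\Psi G$ is represented by a map of vector bundles in degrees $0,1$ which is injective on fibres outside a finite set.
Its cokernel $\Psi G[1]$ is torsion free, of class $-\Psi v-\Psi^2v=v$.
\end{proof}

Any torsion free sheaf of class $v$ has the form $gE_{Z'}$ with $g\in A\times\hat A$ and $Z'\in K$.

\section{Invariant divisors on the Kummer fourfold}

In this section, we prove the following statement.

\begin{prop}\label{PropOdd}
For $\Omega$ outside a proper analytic subset, every $\Gamma$-invariant divisor in $|3H|$ which passes through $Z_0$ has odd multiplicity at $Z_0$.
\end{prop}

\begin{lem}\label{LemC}
For $\Omega$ outside a proper analytic subset, there is $c\in H^0(K,3H)$ with $\Gamma$-invariant divisor and $c(Z_0)\neq0$.
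\end{lem}

\begin{proof}
Alternating sections of $\cO(2\Theta)^{\boxtimes3}$ on $\{z_1+z_2+z_3=0\}\subset A^3$ give sections of $H$.
For column vectors $a,b\in\ZZ^2$, put $\varepsilon(a,b)=0$ if $\det(a,b)$ is even.
Otherwise, let $\varepsilon(a,b)$ be the sign of $(a,b)$ in ${\rm GL}_2(\mathbb{F}_2)\simeq\mathfrak{S}_3$.
For $k\in(\ZZ/3)^2$, set
$$
u_k=\sum_{a+b\equiv k\ (3)}\varepsilon(a,b)\exp\Big(\frac{\pi i}{3}({}^ta\Omega a-{}^ta\Omega b+{}^tb\Omega b)+2\pi i({}^taz_1+{}^tbz_2)\Big).
$$
These series are sections of $\cO(2\Theta)^{\boxtimes3}$.
The substitutions $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(b-a,-a)$ show that they are alternating.

Translation by $n/3$, with $n\in\ZZ^2$, multiplies $u_k$ by a cube root of unity.
Translation by $\Omega n/3$ corresponds to $(a,b)\mapsto(a+2n,b+2n)$, and permutes the $u_k$ up to a common factor.
The involution $\iota$ sends $u_k$ to $u_{-k}$.
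So $c=\sum_ku_k^3$ has an invariant divisor.

The value $c(Z_0)$ is holomorphic in $\Omega$.
We evaluate it at $\Omega=i\tau\cdot{\rm id}$, and put $r=e^{-\pi\tau/3}$.
The general term of $u_k(Z_0)$ is
$$
\varepsilon(a,b)(-1)^{a_1+b_2}\,r^{N(a_1,b_1)+N(a_2,b_2)},\qquad N(x,y)=x^2-xy+y^2 .
$$
The least possible exponent is $2$, and it occurs only for $k=(\pm1,\pm1)$.
For $k=(1,1)$, the rows $(a_j,b_j)$ are then two distinct vectors among $(1,0),(0,1),(-1,-1)$.
The six terms add up to $-4r^2$.
The other three values of $k$ give the same sum.
Hence $c(Z_0)=-256r^6+O(r^7)$, which is not identically zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropOdd}]
Linearize $3H$ so that $c$ is $\Gamma$-invariant.
Then $\iota$ acts by $+1$ on the fibre at $Z_0$.
Every character of $\Gamma$ is trivial on $A[3]$.
So an invariant divisor of even multiplicity at $Z_0$ is defined by an invariant section.
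It suffices to show that $c$ spans $H^0(3H)^\Gamma$.

By Proposition \ref{PropABGR}, the higher cohomology of $3H$ vanishes.
We compute traces by the holomorphic Lefschetz formula.
For the identity, the Riemann--Roch formula $\chi(L)=3\binom{q(L)/2+2}{2}$ gives $165$.

A translation by $a\neq0$ fixes exactly the $27$ points $\{x,x+a,x+2a\}$ with $x\in A[3]$.
Its tangent eigenvalues are $\omega,\omega,\omega^2,\omega^2$, where $\omega=e^{2\pi i/3}$.
So its trace has absolute value at most $27/9=3$.

The remaining $81$ elements are conjugate to $\iota$.
By inspection of supports (see also \cite{KM}), the fixed locus of $\iota$ consists of the following:
\begin{itemize}
\item the symplectic surface $S$ which is the closure of the set of triples $\{0,x,-x\}$;
\item the $35$ triples of non-zero $2$-torsion points with sum $0$, and the subscheme with ideal $I_0^2$.
\end{itemize}
On $\det H^0(\cO_Z(2\Theta))$, the involution acts by $+1$ at the $36$ isolated points and by $-1$ along $S$.

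Since $\iota$ acts trivially on $H^2(K)$, the surface $S$ deforms with $K$ in every direction.
So the form $\alpha\mapsto\alpha^2\cdot S$ is proportional to $q$.
It follows that $H^2\cdot S=\mu^2\cdot S=(2\Theta)^2/2=4$.
The tangent and normal bundles of $S$ have trivial first Chern classes.
The Lefschetz number of $kH$ is therefore
$$
(-1)^k\Big(\frac{4k^2}{8}+\beta\Big)+\frac{36}{16}
$$
with a constant $\beta$.
For $k=0$ it equals $3$, so $\beta=3/4$.
For $k=3$ it equals $-3$.
We conclude that
$$
\dim H^0(3H)^\Gamma\leq\frac{165+80\cdot3-81\cdot3}{162}=1 .\qedhere
$$
\end{proof}

\section{Deformation of the extension}

From now on, we fix $A$ satisfying Propositions \ref{PropG} and \ref{PropOdd} and having Picard number at least $2$.
This is possible because period matrices with entries in $\mathbb{Q}(i)$ are dense.

\subsection{Families of abelian surfaces}

Take $D\in{\rm NS}(A)$ with $D\cdot\Theta=0$ and $D^2=-2k<0$.
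For a positive multiple $n$ of $3$, put $w_n=v(\cO(nD))=(1,nD,-n^2k)$.
Then
\begin{equation}\label{EqW}
\langle w_n,\lambda_2\rangle=1,\qquad\langle w_n,v\rangle=2+n^2k,\qquad\langle\lambda_1,v\rangle=3 .
\end{equation}
Let $\Xi$ be the composite of the tensor product with $\cO(-nD)$, the functor $\Psi^{-1}$, and the tensor product with a further line bundle.
Then $\Xi w_n=(0,0,1)$, and $\Xi\lambda_2$ has rank $-1$.
We choose the last line bundle so that $c_1(\Xi\lambda_2)=0$.
We take both line bundles symmetric, so that $\Xi$ commutes with $\iota$.

With $\ell=c_1(\Xi\lambda_1)$, we obtain
$$
\Xi(\Lambda+\ZZ w_n)=H^0(A,\ZZ)\oplus\ZZ\ell\oplus H^4(A,\ZZ).
$$
Since $\Lambda$ is positive definite, $\ell^2>0$.
So $\pm\ell$ is a polarization.

Let $T$ be any smooth algebraic curve through the base point of a three-dimensional versal family of $(A,\pm\ell)$.
Let $\cA\to T$ be the induced family.
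\emph{We transport all objects, functors and classes of Section 2 by $\Xi$, and keep their names.}
The lattice $\Lambda+\ZZ w_n$ is then algebraic on every fibre.
The holomorphic $2$-form $\sigma_t$ of $\cA_t$ is orthogonal to it, so $\Psi\sigma_t=\sigma_t$.
The involution $\iota$ and the torsion points of $\cG_0$ extend over $T$, so $\Gamma$ acts on the family of derived categories.

\begin{lem}\label{LemPsi}
The functor $\Psi$ extends to a $T$-linear autoequivalence of $D^b(\cA)$ commuting with $\Gamma$.
\end{lem}

\begin{proof}
The transforms of the points of $\cA_0$ form a compact open subset of $\Spl(\Psi w_n)_0$.
A universal complex exists since $\langle\Psi w_n,\Psi\lambda_2\rangle=1$.
Lemma \ref{LemCompact} extends this subset to a family of complex tori $\cA'\to T$.
The universal complex induces isomorphisms of Mukai Hodge structures which extend the action of $\Psi$.
As $\Psi\sigma_t=\sigma_t$, the two families have the same periods.
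By the local Torelli theorem, $\cA'\simeq\cA$.

So the kernel of $\Psi$ deforms to all orders on $\cA\times_T\cA$.
By the algebraicity of the stack of complexes \cite{Li} and Artin approximation, it deforms over an \'etale neighbourhood.
Being an equivalence is an open condition.

A deformation of the identity functor is given by a section of $\cG$.
Hence $\iota\Psi\iota\Psi^{-1}$ is a section $h$ with $h(0)=1$.
Replacing $\Psi$ by $h^{1/2}\Psi$, we make it commute with $\iota$.
Conjugation by $\Psi$ is an automorphism of $\cG$, so it fixes every torsion section which it fixes at $t=0$.
\end{proof}

The objects $I_0$ and $\cO_\Theta$ are $\iota$-invariant.
By Proposition \ref{PropSpl}, their spaces of first order deformations on $\cA_0$ are identified with ${\rm Lie}(\cG_0)$, on which $\iota$ acts by $-1$.
So they extend to $\iota$-invariant families $F$ and $Q$ over $T$.

Let $\mathcal{S}\subset\Spl(v)$ be defined by $\mathfrak{a}(E)=\mathfrak{a}(F\oplus Q)$.
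It is smooth of relative dimension $4$ over $T$.
It is $\Gamma$-invariant: an element of $A[3]$ changes $\mathfrak a$ by a torsion section, which is trivial at $t=0$ because $\mathfrak{a}$ is constant on the simply connected manifold $K$.
By (\ref{EqW}), it carries a universal complex $\cE$.

For $g\in\cG$, put $g'=\Psi^{-1}g\Psi$.
By Lemma \ref{LemTransform}, the morphism $g\mapsto\mathfrak{a}(gF\oplus g'Q)$ is constant on $\cG_0$.
By rigidity it is constant on every fibre, that is,
\begin{equation}\label{EqAlb}
\mathfrak{a}(gF\oplus g'Q)=\mathfrak{a}(F\oplus Q).
\end{equation}
In particular, $K$ is an open subset of $\mathcal{S}_0$.
Lemma \ref{LemCompact} gives a smooth proper family
$$
\cK\to T,\qquad\cK\subset\mathcal{S},\qquad K_0=K,
$$
on which $\Gamma$ acts.

For a family $\cF$ of class $v$, let $L(\cF)$ be the inverse of the determinant of the relative complex $\RHom(\Psi Q,\cF)$.
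This complex has Euler characteristic $0$.
For $\cF=\cE$, its fibre at $Z\in K$ is $R\Gamma(I_0\otimes I_Z(2\Theta))$.
So $L(\cE)$ extends $H$, and we denote it by $H$ again.
The Mukai homomorphism identifies $\Lambda^\perp$ with $H^\perp$, and the period of $K_t$ is $\theta_\cE(\sigma_t)$.

\subsection{Persistence of the extension}

\begin{thm}\label{ThmPersist}
For every $E\in\cK$, we have $\Ext^1(E,\Psi E)\neq0$.
\end{thm}

\begin{proof}
Let $C$ be the perfect complex on $\cK$ with fibres $\RHom(\Psi E,E)$.
It has Euler characteristic $3$.
Near $U$ it has amplitude $[0,1]$, by (\ref{EqVanish}) and (\ref{EqRHom}).
Suppose that the theorem is false.
By Serre duality and semicontinuity, $\cH^0(C)$ then has rank $3$, and $\cH^1(C)$ is a torsion sheaf.
We construct a divisor contradicting Proposition \ref{PropOdd}.

\medskip
\noindent
\emph{Step 1. The torsion part deforms near $Z_0$.}
At $t=0$, we have $\RHom(\Psi Q,F)=R\Gamma(I_0\otimes I_0(\Theta))$.
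Since $\vartheta(0)\neq0$, its $H^0$ is spanned by the torsion section, which is even.
Its $H^1$ is two-dimensional and odd.
By Lemma \ref{LemParity}, applied with the trivial involution of $T$, the torsion section extends to a morphism $\alpha:\Psi Q\to F$ over $T$.

Let $x\in Z_0$, and write $Z_0=Z(x,a)$.
For $g\in\cG$ near the corresponding point of $\cG_0$, there is a unique non-split triangle $gF\to E\to g'Q$.
By (\ref{EqAlb}), its middle term lies in $\cK$.
By Lemma \ref{LemU}, the map $g\mapsto E$ is a local isomorphism onto a neighbourhood of $Z_0$ in $\cK$.
So the composite
$$
\alpha_x:\Psi E\longrightarrow g\Psi Q\xrightarrow{\ g\alpha\ }gF\longrightarrow E
$$
is a section of $\cH^0(C)$ near $Z_0$.
By Lemma \ref{LemTransform} (2), on $K$ it is a generator of the torsion of $I_Z\otimes I_Z(3\Theta)$ at the point of $Z$ near $x$.
The three sections $\alpha_x$ thus restrict to a basis of the torsion part.

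\medskip
\noindent
\emph{Step 2. A local equation at $Z_0$.}
By Proposition \ref{PropDouble} (2), a minimal representative of $C$ near $Z_0$ is a matrix $M:\cO^5\to\cO^2$.
The sections $\alpha_x$ span a direct summand of rank $3$ in its kernel.
By our assumption, this summand is the whole kernel.
So $M=(0\ M')$, where $M'$ is a $2\times2$ matrix with $\det M'\neq0$.
Write $\det M'=t^j d$, with $d$ not divisible by the local parameter $t$ of $T$.

By Lemma \ref{LemParity}, the matrix $M$ vanishes on the fixed curve of $\iota$ through $Z_0$.
This curve is \'etale over $T$, so $d(Z_0)=0$.
At $Z_0$, the involution acts on the source and target of $M'$ by $+1$ and $-1$.
Therefore $\iota^*d=ud$ for a unit $u$ with $u(Z_0)=(-1)^2=1$.
It follows that $d|_K$ has positive even multiplicity at $Z_0$.

\medskip
\noindent
\emph{Step 3. The class of the divisor.}
Write the divisor of the torsion sheaf $\cH^1(C)$ as $jK_0+\mathcal{D}$, where $\mathcal{D}$ does not contain $K_0$.
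Near $U$, we have
$$
\cO(\mathcal{D})\simeq\det\cH^0(C)\otimes(\det C)^{-1}.
$$
Let $R\subset\cH^0(C|_U)$ be the rank $3$ bundle given by the torsion part.
It is saturated, by (\ref{EqTorsion}).
The injection $\cH^0(C)|_U\to\cH^0(C|_U)$ has image $R$ near $Z_0$, so its image lies in $R$ everywhere.
The sheaf $\cH^0(C)$ is reflexive near $U$, hence locally free along $U$ outside a subset of codimension $2$.
Let $\mathcal{D}'$ be the divisor of the determinant of $\cH^0(C)|_U\to R$.
It avoids $Z_0$.

The divisor $B=\mathcal{D}|_U+\mathcal{D}'$ is effective and $\Gamma$-invariant.
It is algebraic, since the sheaves and maps used to define it are restrictions of coherent data on $K$.
Let $\cI$ be the universal ideal on $U\times A$, and let $\pi$ be the projection to $U$.
The isomorphism (\ref{EqRHom}) holds in families up to a line bundle on $U$.
This twist has no effect on the following determinant, as $\chi(I_Z^2(3\Theta))=0$:
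$$
\cO(B)\simeq\det R\otimes(\det C|_U)^{-1}\simeq\big(\det R\pi_*\cI^2(3\Theta)\big)^{-1}\simeq\det\pi_*\big((\cO/\cI^2)(3\Theta)\big).
$$
We have $c_1(\pi_*(\cO/\cI))=-\delta$.
The determinant of $\cI/\cI^2$ is the inverse of the relative dualizing sheaf of the universal subscheme, and the norm of that sheaf is $2\delta$.
So $c_1(\pi_*(\cI/\cI^2))=-2\delta-2\delta$.
The twist by $3\Theta$ contributes $9\mu$.
Thus $B$ has class
$$
9\mu-5\delta=3H+\Delta,
$$
which equals $3H$ on $U$.

By Lemma \ref{LemU}, the section of $3H$ defining $B$ extends to $K$ with at most a pole along $\Delta$.
A pole of order $m>0$ would give an effective divisor in $|3H+m\Delta|$ not containing $\Delta$.
This is impossible, because $q(3H+m\Delta,\Delta)=-6m<0$, while distinct prime divisors have non-negative pairing.

So $B$ extends to a $\Gamma$-invariant member of $|3H|$.
By Step 2, it has positive even multiplicity at $Z_0$.
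This contradicts Proposition \ref{PropOdd}.
\end{proof}

\section{Construction of the self-maps}

In this section, we prove the main theorem.

\begin{thm}\label{ThmMain}
Let $X$ be a hyperk\"ahler fourfold of generalized Kummer type with a polarization of square $2$ and divisibility $2$.
Then there is a dominant rational map $\varphi:X\dashrightarrow X$ with $\varphi^*\sigma=-2\sigma$.
Its degree is $16$.
\end{thm}

A rational map with $\varphi^*\sigma=e\sigma$ and $e\neq0$ is dominant of degree $|e|^4$, as one sees by integrating $(\sigma\bar\sigma)^2$.
It is \'etale on its domain of definition.

\subsection{Maps on the fibres of $\cK$}

\begin{prop}\label{PropMaps}
There is a constant $N$, independent of $n$ and $T$, with the following property.
If $t$ is small and $H$ is ample on $K_t$, there is a rational map $\varphi_t:K_t\dashrightarrow K_t$ with
$$
\varphi_t^*\sigma=-2\sigma,\qquad\varphi_t^*H\cdot H^3\leq N .
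$$
\end{prop}

\begin{proof}
\emph{Construction.}
By (\ref{EqVanish}), the relative complex $\RHom(\cE,\Psi\cE)$ is locally a complex of vector bundles $V^1\to V^2\to\cdots$ starting in degree $1$.
Its first cohomology sheaf is reflexive.
By Proposition \ref{PropDouble} and Theorem \ref{ThmPersist}, it has rank $1$.
So it is a line bundle $\cL^{-1}$, and there is a universal triangle
$$
\Psi\cE\otimes\cL\to\mathcal{W}\to\cE
$$
over $\cK$.
At a point $Z\in K$ as in Proposition \ref{PropG}, it restricts to (\ref{EqG}).

The map $\mathfrak{a}(\Psi\mathcal{W}[1])$ is constant on each fibre $K_t$.
By Propositions \ref{PropSpl} and \ref{PropG}, there is a section $g$ of $\cG$ such that
$$
\cE'=g\Psi\mathcal{W}[1]
$$
satisfies $\mathfrak{a}(\cE')=\mathfrak{a}(F\oplus Q)$ and $\cE'_Z\in K$.
Thus $\cE'$ defines a holomorphic map over $T$ from a neighbourhood of $Z$ to $\cK$.

Fix a small $t$ with $H$ ample on $K_t$.
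The set
$$
\{(x,y)\in K_t\times K_t\mid\Hom(\cE'_x,\cE_y)\neq0\}
$$
is Zariski closed.
By Lemma \ref{LemCompact}, it is the graph of that holomorphic map over a non-empty open set.
So one of its components is the graph of a rational map $\varphi_t$.
On a dense Zariski open set $K_t^\circ$, the families $\cE'$ and $\varphi_t^*\cE$ agree up to a line bundle.

\medskip
\noindent
\emph{The $2$-form.}
The Chern character is additive in triangles, $g$ acts trivially on cohomology, and $\Psi\sigma_t=\sigma_t$.
Hence
$$
\theta_{\cE'}(\sigma_t)=-\theta_{\Psi\cE}(\sigma_t)-\theta_{\Psi^2\cE}(\sigma_t)=-2\theta_\cE(\sigma_t).
$$
The restriction $H^{2,0}(K_t)\to H^2(K_t^\circ,\CC)$ is injective, so $\varphi_t^*\sigma=-2\sigma$.

\medskip
\noindent
\emph{The degree bound.}
Let $h\in\cG_t$.
We claim that $\RHom(h\Psi Q,\cE)$ and $\RHom(h\Psi Q,\cE')$ have amplitude $[0,1]$.
By compactness, it suffices to check this at $t=0$.
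The fibres of the first complex have the form $R\Gamma(I_y\otimes I_Z(2\Theta)\otimes P)$, with $y\in A$ and $P\in\hat A$.
By (\ref{EqCones}), those of the second are extensions of complexes of the forms $\RHom(h_1\cO_\Theta,E_Z)[1]$ and $\RHom(h_2I_0,E_Z)$.
All three have cohomology only in degrees $0$ and $1$.

Their determinants are therefore regular sections of $H$ and $L(\cE')$ on $K_t$.
Let $D_h$ be the zero locus of the first.
A point $Z\in K$ lies outside $D_h$ for general $h$ as soon as $h^0(I_Z(2\Theta)\otimes P)=1$ for general $P$.
This holds on $U$ by Lemma \ref{LemTransform} (3).
It holds on $\Delta$ by restriction to a translate of $\Theta$ containing $Z$.
So $\bigcap_hD_h$ has codimension at least $2$ in $K$, and hence in $K_t$.

As $\varphi_t$ contracts no divisor, $\varphi_t^*D_h$ has no component outside $K_t^\circ$ for general $h$.
On $K_t^\circ$, it is the zero divisor of the second determinant.
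Consequently $L(\cE')-\varphi_t^*H$ is effective, and
$$
\varphi_t^*H\cdot H^3\leq L(\cE')\cdot H^3 .
$$

We compute the right hand side on $K$.
There $c_1(L(\cE'))$ is a fixed class plus a fixed multiple of $c_1(\cL|_K)$.
Let $\cL_0$ be defined in the same way as $\cL$, but on $K$ alone.
Then $\cL|_K=\cL_0(B')$, where $B'$ is the divisor along which a local generator $\xi$ of $\ker(V^1\to V^2)$ vanishes on $K$.

Put $p={\rm rank}\,V^1$.
The matrix $V^1\to V^2$ has generic rank $p-1$, both on $\cK$ and on $K$.
By Cramer's rule, the minors of any $p-1$ of its rows form a multiple of $\xi$.
So $B'$ is bounded by the divisorial part of the ideal of $(p-1)$-minors on $K$.
This is a non-zero Fitting ideal of the original complex on $K$, independent of $n$ and $T$.
Only finitely many $B'$ can occur, and we obtain $N$.
\end{proof}

\subsection{The locally complete family}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
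Let $\Sigma\subset\mathfrak{M}$ be the set of pairs $(X,H)$ having a rational self-map with $\varphi^*\sigma=-2\sigma$ and $\varphi^*H\cdot H^3\leq N$.
By the Khovanskii--Teissier inequalities, the graphs of these maps have bounded degree.
So they lie in finitely many relative Chow varieties.
Being the graph of a map of degree $16$ is a constructible condition.
On a smooth stratum of such graphs, the multiplier of $\sigma$ is holomorphic of absolute value $2$, hence locally constant.
Therefore $\Sigma$ is constructible.

Let ${\rm Def}$ be the four-dimensional deformation space of $(K,H)$.
We identify it with a neighbourhood of the period of $K$ in the period domain of $\Lambda^\perp$.
A multiple of $H$ is base point free on $K$ and has no higher cohomology, so it defines a morphism on the universal family.
The points of ${\rm Def}$ over which this morphism is not finite form a closed analytic subset.
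This subset is proper, because the very general fibre has Picard number one.
Outside it, $H$ is ample.

Suppose that $\Sigma$ is not dense.
The period map from $\mathfrak{M}$ to an arithmetic quotient is algebraic by Borel's theorem.
So the periods of $\Sigma$ lie in a proper algebraic subset of that quotient.
Its inverse image in ${\rm Def}$, together with the non-ample locus, is a proper closed analytic subset $\mathcal{Z}$.

By Proposition \ref{PropMaps}, the set $\mathcal{Z}$ contains the germ of periods of every family $\cK\to T$.
For fixed $n$, the curve $T$ is an arbitrary smooth algebraic curve through the base point of the versal family, whose periods fill the germ of $w_n^\perp$.
So $\mathcal{Z}$ contains the germ of the hypersurface $w_n^\perp\cap{\rm Def}$.

These germs are pairwise distinct.
Indeed, $f$ and $D$ lie in $\Lambda^\perp$, and
$$
\frac{\langle w_n,f\rangle}{\langle w_n,D\rangle}=\frac{1}{nk}-n
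$$
is strictly decreasing in $n$.
A proper analytic germ cannot contain infinitely many hypersurfaces.
Thus $\Sigma$ is dense, and it contains a Zariski open subset of $\mathfrak{M}$.

Now let $(X,H)\in\mathfrak{M}$ be arbitrary.
It is the special fibre of a smooth projective family over a curve whose general fibre lies in $\Sigma$.
After a finite base change, the graphs form a family.
Their limit is an effective cycle on $X\times X$ which has degree one over the first factor and pulls back $\sigma$ to $-2\sigma$.
Exactly one of its components dominates the first factor, and this component is the graph of a rational map $\varphi$.
The other components act as zero on holomorphic forms, since the resulting forms vanish on a dense open set.
Hence $\varphi^*\sigma=-2\sigma$.
\end{proof}

Amerik and Campana \cite{AC} proved the following.
On a projective manifold with trivial canonical bundle and Picard number one, a very general orbit of a dominant rational self-map of degree greater than one is Zariski dense.
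This gives our last statement.

\begin{cor}
A very general member of $\mathfrak{M}$ is a hyperk\"ahler fourfold of Picard number one with a rational self-map of degree $16$, whose very general orbit is Zariski dense.
Its second Betti number is $7$, so it is not deformation equivalent to the variety of lines on a cubic fourfold.
\end{cor}

\end{document}
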